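# Dynamic Distances in a Planar Digraph with Real Edge Weights in $\tilde O(n^{7/11})$ Time

Claude

*Autonomous unpublished manuscript*

## Abstract

A dynamic distance oracle reports shortest path distances in a graph whose edge weights change over time. We give a deterministic oracle for $n$-vertex planar digraphs with real edge weights. After $\tilde O(n^{12/11})$ preprocessing time, it answers an exact distance query in $\tilde O(n^{7/11})$ time and handles an arbitrary change of an edge weight in $\tilde O(n^{7/11})$ amortized time. The previous bound of $\tilde O(n^{2/3})$ per operation dates from 2001, and its exponent had not been improved even for non-negative weights. Within the new bound we can also maintain whether the girth is below a given threshold, and in particular whether there is a negative cycle.

## 1 Introduction

A *dynamic distance oracle* for a digraph $G$ supports two operations, which arrive online. An *update* gives an edge a new weight in $\mathbb R\cup\{\infty\}$, so it can also delete or restore the edge. A *query* asks for the distance between two vertices. The problem is closely tied to the girth, since one query gives the length of a shortest cycle through a given edge.

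For planar digraphs, the static versions of these problems are well understood. Wulff-Nilsen [20] computed the girth with real weights in $O(n\log^3 n)$ time by combining the Dijkstra variant of Fakcharoenphol and Rao [6], Klein's multiple-source shortest path algorithm [11], and reduced costs. For non-negative weights, $O(n\log\log n)$ time suffices [13]. An exact distance oracle with polylogarithmic query time [2] can now be built in $n^{1+o(1)}$ time [14].

The dynamic problem has seen less progress. In 2001, Fakcharoenphol and Rao [6] obtained $\tilde O(n^{2/3})$ amortized time per operation for non-negative weights. Later work improved the logarithmic factors [7, 11], allowed new edges to be inserted [8], and extended the bound to negative weights [9]. Karczmarz [10] obtained the same bound for maintaining the girth. The exponent has stayed at $2/3$, and Mozes and Prigan [14] list it as the best known in 2026.

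In the other direction, Abboud and Dahlgaard [1] showed that $O(n^{1/2-\epsilon})$ time per operation would give a truly subcubic algorithm for all-pairs shortest paths. A bound of $\tilde O(\sqrt n)$ is known when the whole sequence of updates is given in advance [4].

We lower the exponent for the online problem to $7/11$. Our oracle is deterministic and exact, and it allows negative weights. As in [6], the underlying planar graph is fixed and the update bound is amortized.

Earlier oracles divide the graph into pieces of size $r$. After an update they recompute all distances between the boundary vertices of one piece in $\tilde O(r)$ time, and indeed one update can change all of these distances. We maintain them implicitly in $\tilde O(r^{7/8})$ amortized time. Where many shortest paths merge, their lengths can be recovered from a few shortest path computations, which we repeat after every update. The remaining distances are stored, and planarity implies that one weight increase invalidates only a small fraction of them.

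Keeping stored paths uncongested, and handling weight decreases separately in phases, are ideas from dynamic all-pairs shortest paths in general graphs [17, 19]. The observation that two merging paths capture all sources between them is used in the static algorithm of Das, Kipouridis, Probst Gutenberg and Wulff-Nilsen [3].

Section 2 gives definitions and the results we cite. Section 3 sets up shortest path searches in a piece, using known techniques. Sections 4 and 5 contain the main argument, which deals with weight increases. Section 6 completes the oracle, Section 7 applies it to the girth, and Section 8 has some closing remarks.

## 2 Definitions and Notation

The notation $\tilde O$ hides factors polylogarithmic in $n$. Adding, subtracting or comparing weights takes constant time. Until Section 7, the graph has no negative cycle.

By subdividing and adding edges, we may assume that $G$ is a simple plane triangulation in which each edge consists of two opposite *darts*. Darts that do not come from the input have weight $\infty$.

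**Unique shortest paths.** We use a perturbation as in [5]. Choose an integer $\alpha(e)$ for each dart $e$ so that opposite darts have opposite values and the counterclockwise sum around each bounded face is $1$. This takes linear time, working up a spanning tree of the dual rooted at the outer face. Replace a finite weight $w(e)$ by the vector $(0,w(e),1,\alpha(e))$ and an infinite weight by $(1,0,1,\alpha(e))$. Vectors are compared lexicographically. True distances can be read from the first two coordinates, and every cycle now has positive length.

Shortest paths are unique in every connected subgraph. Otherwise, take two distinct shortest paths with the same ends and as few edges as possible. By minimality they share no inner vertex, so they form a simple cycle. Their fourth coordinates then differ by the number of faces of $G$ that it encloses, a contradiction.

We write $\pi_R(u,v)$ for the shortest path in a subgraph $R$ and $d_R(u,v)$ for its length. The algorithms we cite only add, subtract and compare weights, so they apply to these vectors.

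**Pieces.** A *region* is a connected subgraph $R$ with a set $\partial R$ of *boundary vertices*, which lie on $O(1)$ faces of $R$ called *holes*. We assign each boundary vertex to one hole containing it. From a *centre* inside each hole we draw curves, called *stubs*, to the vertices assigned to it. The stubs meet only at the centre and order these vertices cyclically. An *arc* is a set of consecutive vertices in this order, possibly none or all of them.

Let $h=\lceil n^{2/11}\rceil$. The recursive division of Klein, Mozes and Sommer [12] gives the following in linear time.

- $G$ is the union of $O(n/h^4)$ regions called *pieces*, each with $O(h^4)$ vertices and $O(h^2)$ boundary vertices. A vertex shared by several pieces is a boundary vertex of each.
- Each piece $P$ is the union of $O(h)$ regions called *subpieces*, each with $O(h^3)$ vertices and $O(h^{3/2})$ boundary vertices. The boundary of a subpiece includes all its vertices that lie in another subpiece or in $\partial P$.

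If an edge lies in several pieces, its darts keep their weights in one of them and have weight $\infty$ in the others. We do the same for the subpieces of a piece. An update therefore affects one piece and one subpiece.

**Cited results.** A *feasible price function* is a function $p$ on vertices with $p(u)+w(u,v)\ge p(v)$ for every edge $(u,v)$. A *Monge block* is a complete bipartite digraph from an ordered set of *rows* to an ordered set of *columns* whose weights satisfy
$$M(x,y)+M(x',y')\le M(x,y')+M(x',y)\qquad\text{for } x<x',\ y<y'.$$

- **(A)** A feasible price function of a planar digraph with $m$ vertices and no negative cycle can be found in $\tilde O(m)$ time [6, 15].
- **(B)** A region with $m$ vertices and a feasible price function can be preprocessed in $\tilde O(m)$ time to give access to the shortest path trees from and to all its boundary vertices [11]; see also [2]. In any of these trees, one can find in $\tilde O(1)$ time the length and the first and last darts of the path between a vertex and the root. In the same time, one can find the lowest common ancestor of two vertices and the tree edges leading from it towards them.
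- **(C)** Suppose a digraph is a union of Monge blocks with $m$ rows and columns in total, each weight can be read in $\tilde O(1)$ time, and a feasible price function is known. Given initial labels $\ell(x)$ on some vertices, all values $\min_x(\ell(x)+d(x,y))$ and a corresponding shortest path forest can be found in $\tilde O(m)$ time. This is the Dijkstra variant of [6] with the range minimum structure of [9]. It also applies to the reversed graph.

## 3 Searching a Piece

We first split the boundary distances of a region $R$ into Monge blocks. Such decompositions are known [6, 15], but we need one that only looks at distances.

For each pair of holes of $R$, fix a simple dual path between them. Append a coordinate to the weights in $R$ which is $1$ or $-1$ on darts crossing this path, according to direction, and $0$ elsewhere. This does not change shortest paths. When distances of $R$ are used in a larger graph, the coordinates appended for $R$ are dropped, which preserves the Monge inequality.

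**Lemma 1.** *Suppose $d_R$ can be read on $\partial R\times\partial R$ in $\tilde O(1)$ time. In $\tilde O(|\partial R|)$ time, we can cover all ordered pairs of distinct boundary vertices by Monge blocks with weights $d_R$, so that each vertex is in $O(\log n)$ blocks.*

*Proof.* If $\pi_R(x,y')$ and $\pi_R(x',y)$ meet, exchanging their suffixes proves the Monge inequality for $x,x',y,y'$.

For pairs on the same hole, split its vertices into two arcs of nearly equal size. Take the two blocks between these arcs, with rows and columns ordered in opposite directions around the hole. The two paths above then have interleaved ends, so they meet. Recurse on each arc.

For two different holes, remove small discs around their centres to obtain an annulus. Number their vertices $u_1,u_2,\dots$ and $v_1,v_2,\dots$, starting at the chosen dual path and going around the annulus in the direction that counts as positive. Let $\omega(i,j)$ be the appended coordinate of $d_R(u_i,v_j)$.

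The universal cover of the annulus is a strip. Along each side of it, the lifted stubs are ordered lexicographically by sheet and index. The lift of $\pi_R(u_i,v_j)$ that starts at $(0,i)$ ends at $(\omega(i,j),j)$. The paths from $u_i$ form a tree, and distinct lifts of a tree are disjoint. Hence
$$(\omega(i,j),j)<(\omega(i,j')+1,j')\qquad\text{for all }j,j'.$$
So $\omega(i,\cdot)$ is non-increasing and varies by at most $1$. Symmetrically, $\omega(\cdot,j)$ varies by at most $1$, so $\omega$ takes at most three values.

Use binary search to split each row into at most two intervals with constant $\omega$, and split these into $O(\log n)$ dyadic intervals. For each dyadic interval and each value of $\omega$, make a block of the rows that use this interval with this value. For $i<i'$ and $j<j'$ in one block, the lifts of $\pi_R(u_i,v_{j'})$ and $\pi_R(u_{i'},v_j)$ from sheet $0$ have interleaved ends. The paths therefore meet. □

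The next lemma is a simple case of the technique of Overmars and van Leeuwen [16].

**Lemma 2.** *For a Monge block $M$ whose weights can be read in $\tilde O(1)$ time, we can maintain an initially empty set of active rows $x$ with offsets $\delta(x)$. Activating a row, deactivating a row, and finding $\min_x(\delta(x)+M(x,y))$ for a column $y$ each take $\tilde O(1)$ time.*

*Proof.* Use a balanced binary tree on the rows, creating nodes only when needed. By the Monge inequality, the active rows under the left child of a node are at least as good as those under the right child on a prefix of the columns, and worse on the rest. Store the end of this prefix at the node. A query follows one path down the tree. An update recomputes the prefixes along one path, bottom up, each by binary search. □

Now fix a piece $P$. Its *portals* are the boundary vertices of its subpieces. The *mass* $\mu(y)$ of a portal $y$ is the number of subpieces of $P$ containing it. The total mass is $N=O(h^{5/2})$.

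For each subpiece $L$, we apply (A) and (B), tabulate $d_L$ on $\partial L\times\partial L$, and apply Lemma 1. This takes $\tilde O(h^3)$ time. The union of the blocks of all subpieces is the *portal graph*. Distances in it equal distances in $P$, and a portal $y$ lies in $\tilde O(\mu(y))$ of its blocks. We keep a feasible price function $p$ for it, initially obtained from (A).

A *search from* a vertex $a$ of $P$ computes $d_P(a,y)$ for all portals $y$ by (C). If $a$ is not a portal, the initial labels are the distances from $a$ to the boundary of its subpiece, given by (B). A *search to* $a$ is symmetric. Each search takes $\tilde O(h^{5/2})$ time. Two searches and one run of Dijkstra's algorithm with reduced costs in a subpiece give any single distance in $P$ in $\tilde O(h^3)$ time.

When the weight of a dart $e=(a,b)$ changes, we preprocess its subpiece again. After an increase, $p$ is still feasible. After a decrease to $w'(e)$, we replace it by
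$$p'(y)=\min\Big\{p(y),\ \min_x\big(p(x)+d_P(x,a)\big)+w'(e)+d_P(b,y)\Big\},\tag{1}$$
where $x$ ranges over the portals and the distances are the old ones. A new shortest path uses $e$ at most once, so $p'(y)=\min_x(p(x)+d'_P(x,y))$ for the new distances $d'_P$. Thus $p'$ is feasible. In total, the portal graph is updated in $\tilde O(h^3)$ time.

## 4 Comparing Distances from a Hole

Fix a piece $P$ and one of its holes, and write $d$ and $\pi$ for $d_P$ and $\pi_P$. Let $U$ be the set of $O(h^2)$ vertices assigned to the hole. We call them *sources*. Our aim is to maintain $d(u,y)$ for every source $u$ and portal $y$. If there is only one source, a search after each update suffices, so assume $|U|\ge2$.

The *profile* of a vertex $y$ is the function $u\mapsto d(u,y)$ on $U$.

**Lemma 3.** *For all vertices $y,y'$ of $P$ and every $\lambda$, the sources $u$ with $d(u,y)-d(u,y')\le\lambda$ form an arc. The same holds with strict inequality.*

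*Proof.* Let $X$ be the set of all vertices of $P$ that satisfy the inequality. By the triangle inequality, $\pi(x,y)$ stays in $X$ if $x\in X$, and $\pi(x,y')$ stays outside $X$ if $x\notin X$. So $X$ and its complement are each connected or empty. Two disjoint connected sets cannot interleave around a face. □

Choose $\min\{h,|U|\}$ evenly spaced sources as *markers*. A *group* is the arc from one marker to the next, including both ends. There are at most $h$ groups, each with $O(h)$ sources. Each step from a source to the next belongs to exactly one group.

The *name* of a profile on a group identifies its sequence of consecutive differences there. We obtain it in $\tilde O(h)$ time by inserting the sequence into a trie. Two profiles differ by a constant on a group exactly when their names on it agree. A profile is *available* if each of its values and names can be read in $\tilde O(1)$ time. A search to $y$ makes the profile of $y$ available in $\tilde O(h^{5/2})$ time.

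**Lemma 4.** *If the profiles of $y$ and $y'$ are available, we can find a source minimizing $\varphi(u)=d(u,y)-d(u,y')$ in $\tilde O(h)$ time.*

*Proof.* Let $\lambda$ be the least value of $\varphi$ at a marker. Scan every group on which $\varphi$ is not constant and which has an end with value $\lambda$. Return the best source seen, including the markers.

Suppose the arc $\{\varphi<\lambda\}$ is non-empty. It contains no marker, so it lies inside one group. The arc $\{\varphi\le\lambda\}$ contains it and also contains a marker, so it contains an end of that group. Hence that group is scanned.

The set $\{\varphi=\lambda\}$ consists of at most two arcs, so at most four steps enter or leave it. Each scanned group contains such a step, so at most four groups are scanned. □

**Lemma 5.** *Let $S$ be a set of $\tilde O(h)$ vertices with available profiles. After $\tilde O(h^3)$ preprocessing time, the following takes $\tilde O(h)$ time. Given a non-empty $S'\subseteq S$ and offsets $\kappa(c)$ for $c\in S'$, partition $U$ into $O(|S'|)$ arcs, each with a vertex $c\in S'$ that minimizes $d(u,c)+\kappa(c)$ throughout the arc.*

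*Proof.* For every pair in $S$, use Lemma 4 to find sources where the difference of their profiles is smallest and largest. Break ties between vertices of $S$ by a fixed order.

For any offsets, the sources where $c$ beats $c'$ form an arc. Testing the two precomputed sources shows whether this arc is empty or all of $U$. Otherwise, one of them is in the arc and the other is not, and two binary searches find its ends.

Cut the cyclic order anywhere. Two of the functions change order at most twice, so the lower envelope of any $m$ of them has at most $2m-1$ intervals [18]. Compute the envelopes of two halves of $S'$ recursively and merge them interval by interval. □

A *cell* is a pair $(I,y)$ of a group and a portal. Its *values* are the distances $d(u,y)$ for $u\in I$, and its mass is $\mu(y)$.

Let $u_0,u_1$ be the ends of $I$. The paths $\pi(u_0,y)$ and $\pi(u_1,y)$ coincide from their first common vertex $m$ onwards. If $m\ne y$, their first common dart is the *key* of the cell. Otherwise the cell has no key.

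Suppose the cell has key $z$. The stubs of $u_0$ and $u_1$ and the paths $\pi(u_0,m)$ and $\pi(u_1,m)$ form a simple closed curve $J_I$. Its *inside* is the side that, at the centre of the hole, contains the sector belonging to $I$. We call the cell and its key *outward* if $z$ leaves $J_I$ towards the outside, and *inward* otherwise. This depends only on $I$ and $z$. It is decided by the cyclic order at $m$ of $z$ and the two edges or stubs of $J_I$.

**Lemma 6.**

1. *If $(I,y)$ and $(I,c)$ have the same outward key, then for all $u\in I$,*
$$d(u,y)=d(u,c)+d(u_0,y)-d(u_0,c).\tag{2}$$
2. *For each portal $y$, at most one cell $(I,y)$ is inward.*

*Proof.* The path from $m$ to $y$ meets $J_I$ only at $m$. So if the key $z$ is outward, $y$ lies strictly outside $J_I$. Every $u\in I$ lies inside or on $J_I$, so $\pi(u,y)$ meets one of the two paths that form the curve. By uniqueness, it follows that path to $m$ and continues along $z$. Hence $d(u,y)=d(u,m)+d(m,y)$. The same holds for $c$, and (2) follows.

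If $z$ is inward, the same argument shows that $\pi(u,y)$ contains $z$ for every source $u$ not in the interior of $I$. This includes all markers.

Suppose $(I,y)$ and $(I',y)$ are both inward, with $I\neq I'$. Each of their keys then lies on the paths from both ends of the other group, so neither key comes strictly after the other. The keys are therefore equal, and so are the merging vertices $m$.

The paths from the ends of $I'$ to $m$ start outside or on $J_I$ and follow it once they meet it. Thus $J_{I'}$ avoids the inside of $J_I$, and vice versa. Two open discs that avoid each other's boundaries are equal or disjoint. The two insides differ near the centre of the hole, yet both contain $y$. This is a contradiction. □

**Lemma 7.** *For a group $I$, the keys of all cells $(I,y)$, and whether they are outward, can be found in $\tilde O(h^{5/2})$ time.*

*Proof.* Search from $u_0$ and $u_1$. For each portal $y$ we record the first common vertex $m(y)$, the edges or stubs by which the two paths enter it, and the key if there is one. We process the portals by increasing number of edges of $\pi(u_0,y)$.

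For $y\ne u_i$, the search from $u_i$ gives a suffix $\pi_{L_i}(x_i,y)$ of $\pi(u_i,y)$, where $x_i\ne y$ is a portal and $L_i$ is a subpiece. If $y\in\{u_0,u_1\}$ or the two suffixes end with different darts, then $m(y)=y$.

Otherwise, consider the tail of their common last dart. If it is a portal, call it $x$. If it is not, then $L_0=L_1$, and we let $x$ be the first common vertex of the two suffixes, found by (B). In the latter case, if $x\notin\{x_0,x_1\}$, then $m(y)=x$ and (B) supplies the record.

In all remaining cases, $x\neq y$ is a portal on both paths. We copy its record, adding the dart that follows $x$ as the key if $m(x)=x$. Each portal takes $\tilde O(1)$ time. □

## 5 Handling Weight Increases

We keep the piece and hole of Section 4 and assume in this section that weights only increase.

A *class* of a group $I$ is the set of all portals $y$ for which $(I,y)$ has a given outward key. A class is *heavy* if its mass is at least $N/h$, and *light* otherwise. A group has at most $h$ heavy classes. Between updates we maintain three invariants.

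- **(I1)** Each cell is *stored* or *copied*. A stored cell holds its current values and its name. A copied cell holds an offset and a pointer to an explicit profile, which give its current values by (2), as well as its name.
- **(I2)** For each group and each outward key, the stored cells with that key have total mass less than $N/h$.
- **(I3)** For each group $I$, source $u\in I$ and block of the portal graph, we have a structure from Lemma 2. Its active rows are the rows $x$ for which $(I,x)$ is stored, with offsets $d(u,x)$.

By (I1), the profile of every portal is available. Given its values, storing or discarding a cell $(I,y)$ takes $\tilde O(h\mu(y))$ time, including the changes required by (I3).

Suppose the weight of $e=(a,b)$ is to be increased. A cell $(I,y)$ is *hit* if, before the increase, $\pi(u,y)$ contains $e$ for some $u\in I$. A cell that is not hit keeps its paths, and hence its values and its key. We proceed in five steps.

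**Step 1: discard the stored cells that are hit.** With the old weights, search to $a$ and from $b$. For a portal $y$, the set of sources whose path to $y$ contains $e$ is
$$D(y)=\{u\in U: d(u,a)+w(e)+d(b,y)\le d(u,y)\}.$$
By Lemma 3 it is an arc. Use Lemma 4 to find a source $u^*$ minimizing $d(u,a)-d(u,y)$.

If $u^*\notin D(y)$, then $D(y)$ is empty. Otherwise, $(I,y)$ is hit exactly when $I$ contains $u^*$ or has an end in $D(y)$. So we find the hit cells in $\tilde O(h)$ time per portal. We then discard the stored cells that are hit and forget all copied cells.

**Step 2: change the weight.** Update the portal graph. For the new blocks of the changed subpiece, build the structures of (I3) from the remaining stored cells. There are $O(h^2)$ pairs $(I,u)$ and $O(h^{3/2})$ boundary vertices, so this takes $\tilde O(h^{7/2})$ time. From now on, $d$ denotes the new distances.

**Step 3: find the classes.** Apply Lemma 7 to every group and sort its outward cells by key. This takes $\tilde O(h^{7/2})$ time and also gives the distances from all markers to all portals.

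**Step 4: copy the heavy classes.** There are at most $h^2$ heavy classes over all groups. In any family of them, some portal belongs to at least a $1/h$ fraction, as we see by averaging with weights $\mu$. The greedy algorithm therefore finds a set $S$ of $O(h\log h)$ portals that meets every heavy class, in $\tilde O(hN)$ time.

Search to each portal of $S$ and preprocess $S$ by Lemma 5. For each heavy class $C$ of a group $I$, choose $c_C\in C\cap S$. Every cell $(I,y)$ with $y\in C$ that is not stored becomes a copied cell pointing to the profile of $c_C$. This is correct by Lemma 6. The step takes $\tilde O(h^{7/2})$ time.

**Step 5: compute and store the remaining cells.** Fix a group $I$. Let $A$ be the set of portals whose cell in $I$ is neither stored nor copied, and let $\mu(A)$ be its mass. Write $M(x,y)$ for the least weight of an edge from $x$ to $y$ in the portal graph. Minima below range over edges that exist.

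For $u\in I$ and $y\in A$, we first compute
$$\ell_u(y)=\min_{x\notin A}\big(d(u,x)+M(x,y)\big).$$
Every $x\notin A$ has a stored cell or lies in a heavy class. The contribution of the stored cells comes from (I3), in $\tilde O(\mu(y))$ time for each $u$.

For a heavy class $C$ of $I$, equation (2) shows that the contribution of $C$ is $d(u,c_C)+\kappa_y(C)$, where
$$\kappa_y(C)=\min_{x\in C}\big(d(u_0,x)-d(u_0,c_C)+M(x,y)\big).$$
The offset $\kappa_y(C)$ does not depend on $u$. To find it, build a structure from Lemma 2 for each heavy class and each block with a row in that class. Since the classes are disjoint, this takes $\tilde O(N)$ time for the group. For a given $y$, the at most $h$ offsets are then found in $\tilde O(h\mu(y))$ time. Lemma 5 gives the minimum over all heavy classes, for all $u\in I$ together, in $\tilde O(h)$ further time.

Now, for each $u\in I$, apply (C) to the subgraph of the portal graph induced by $A$. Use the initial labels $\ell_u$, and label $0$ at $u$ if $u\in A$. A submatrix of a Monge block is a Monge block, so this takes $\tilde O(\mu(A))$ time.

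The result at $y$ is the length of a walk from $u$ to $y$, so it is at least $d(u,y)$. Conversely, take a shortest path from $u$ to $y$ in the portal graph. If it lies in $A$, it is considered by the search. Otherwise, the vertex after its last vertex outside $A$ has a correct initial label, and the rest of the path lies in $A$. So the result is $d(u,y)$.

We store all these cells. The time for the group is $\tilde O(N+h\mu(A))$.

This restores (I1) and (I3). For (I2), consider a group and an outward key. If Step 5 stores no cell with that key, the stored mass with that key has not grown, because surviving cells keep their keys. If it does store one, the class of that key is light, and every stored cell with that key belongs to this class.

To initialize the structure, we build the portal graph and run Steps 3–5 with no stored cells.

A single execution of Step 5 can be expensive. The next lemma bounds the total.

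**Lemma 8.** *The stored cells discarded in one execution of Step 1 have total mass at most $4N$.*

*Proof.* All paths and keys in this proof refer to the weights before the increase.

For each portal $y$, at most two groups contain both a source in $D(y)$ and a source outside it, since $D(y)$ is an arc. These cells have total mass at most $2N$.

Every other hit cell $(I,y)$ has $I\subseteq D(y)$. The paths from both ends of $I$ contain $e$, so the cell has a key. By Lemma 6, the inward cells have total mass at most $N$.

Now fix $I$. For every $y$ with $I\subseteq D(y)$, the key of $(I,y)$ is the first common dart of $\pi(u_0,b)$ and $\pi(u_1,b)$. This dart does not depend on $y$. By (I2), the outward stored cells of this kind have mass less than $N/h$. Summing over at most $h$ groups gives at most $N$. □

All cells together have mass at most $hN$. So during initialization and $t$ increases, the total mass of cells that become stored is at most $hN+4tN$. Each unit of mass costs $\tilde O(h)$ time to compute, store and discard. Building the portal graph takes $\tilde O(h^4)$ time, and all other work takes $\tilde O(h^{7/2})$ time per execution of the steps. Since $N=O(h^{5/2})$, we have proved the following.

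**Lemma 9.** *Under $t$ weight increases in a piece $P$, we can maintain $\tilde O(1)$-time access to $d_P(u,y)$, for all $u\in\partial P$ and all portals $y$, in total time $\tilde O(h^{9/2}+th^{7/2})$, including initialization.*

*Proof.* Use the structure above for each of the $O(1)$ holes of $P$. □

## 6 Handling Arbitrary Updates

Divide the updates to each piece $P$ into *phases* of $h$ updates. During a phase, let $w^\circ(e)$ be the largest weight that $e$ has had since the phase began, and let $d^\circ_P$ denote distances under $w^\circ$. These weights only increase and create no negative cycle. We maintain $d_P^\circ$ by Lemma 9, starting afresh in each phase. This costs $\tilde O(h^{9/2})$ time per phase. We also keep a separate portal graph for the true weights $w$.

Let $S$ be the set of tails of the darts updated in the current phase, so $|S|\le h$. For $u,v\in\partial P$,
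$$d_P(u,v)=\min\Big\{d^\circ_P(u,v),\ \min_{c\in S}\big(d_P(u,c)+d_P(c,v)\big)\Big\}.\tag{3}$$
Indeed, no term is smaller than $d_P(u,v)$, because $w\le w^\circ$. A shortest path either visits $S$ or has the same length under $w$ and $w^\circ$.

After each update to $P$, search to and from every vertex of $S$ under $w$. If $S$ is non-empty, apply Lemma 5 for each hole and each $v\in\partial P$, with offsets $d_P(c,v)$, and keep the resulting arcs. This takes $\tilde O(h\cdot h^{5/2}+h^3)=\tilde O(h^{7/2})$ time.

Now (3) can be evaluated in $\tilde O(1)$ time by binary search. Lemma 1 then covers the boundary distances of $P$ by Monge blocks in $\tilde O(h^2)$ time. The weights in these blocks are never tabulated; they are evaluated when needed.

The blocks of all pieces form a digraph on the boundary vertices of the pieces, with the same distances as $G$. It has $\tilde O(n/h^2)$ rows and columns in total. We keep a feasible price function for it, initially from (A).

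To find the distances in $G$ from a vertex $s$ to all these boundary vertices, search from $s$ in a piece containing it and use the results as initial labels in (C). Distances to a vertex $t$ are found symmetrically. A shortest path from $s$ to $t$ either contains a boundary vertex of a piece or stays within the only piece containing $s$ and $t$. By Section 3, a query therefore takes $\tilde O(n/h^2+h^3)$ time.

Before decreasing the weight of $e=(a,b)$ to $w'(e)$, we query $d_G(b,a)$. The change creates a negative cycle exactly when $w'(e)+d_G(b,a)<0$, and in that case we refuse it. Otherwise we update the global price function by (1), with $G$ in place of $P$ and the boundary vertices of the pieces in place of the portals. Then we update the piece. An increase leaves the global price function feasible. This gives our main result.

**Theorem 1.** *Let $G$ be an $n$-vertex planar digraph with edge weights in $\mathbb R\cup\{\infty\}$ and no negative cycle. There is a deterministic data structure with $\tilde O(n^{12/11})$ preprocessing time and space that answers exact distance queries in $\tilde O(n^{7/11})$ worst-case time and changes the weight of an edge in $\tilde O(n^{7/11})$ amortized time. A change that would create a negative cycle is detected and refused.*

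*Proof.* The first phases of all pieces cost $\tilde O\big((n/h^4)h^{9/2}\big)=\tilde O(n^{12/11})$ time, which we charge to preprocessing. Every later phase is charged to the $h$ updates of the preceding phase of its piece. An update thus takes $\tilde O(h^{7/2}+n/h^2)$ amortized time, and a query takes $\tilde O(n/h^2+h^3)$ time. Both are $\tilde O(n^{7/11})$. The space used by a piece is bounded by the time for one phase. □

## 7 Testing the Girth

The *girth* of $G$ is the length of a shortest cycle. As in [20], it is $\infty$ if there is no cycle and $-\infty$ if there is a negative one. Fix a real $\lambda\ge0$. We now allow all updates and maintain whether the girth is less than $\lambda$. We use the idea of postponing insertions, as in Karczmarz's threshold algorithm [10].

We keep a list of *pending* edges. In the oracle, pending edges have weight $\infty$ and all other edges have their true weights. The graph held by the oracle always has girth at least $\lambda$.

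When an edge is updated, set its weight in the oracle to $\infty$ and make it pending. Then repeatedly take a pending edge $e=(a,b)$ and query the distance from $b$ to $a$.

- If this distance plus $w(e)$ is at least $\lambda$, give $e$ its true weight and remove it from the list. This creates no cycle shorter than $\lambda$.
- Otherwise $G$ has a cycle shorter than $\lambda$. Report this and stop.

If the list becomes empty, the oracle holds $G$ itself, so the girth is at least $\lambda$. Each update adds at most one edge to the list and causes at most one unsuccessful test. It therefore costs $O(1)$ oracle operations, amortized.

**Theorem 2.** *Let $\lambda\ge0$, and let $G$ be an $n$-vertex planar digraph with real edge weights whose girth is initially at least $\lambda$. After $\tilde O(n^{12/11})$ preprocessing time, we can maintain whether the girth is less than $\lambda$ under arbitrary weight updates, deterministically and in $\tilde O(n^{7/11})$ amortized time per update.*

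For $\lambda=0$, this maintains whether $G$ has a negative cycle.

## 8 Concluding Remarks

We have given an exact dynamic distance oracle for planar digraphs with real edge weights that uses $\tilde O(n^{7/11})$ amortized time per operation, polynomially less than the previous $\tilde O(n^{2/3})$. The same bound holds for comparing the girth with a fixed threshold.

A gap to the offline bound of $\tilde O(\sqrt n)$ remains. One source of loss is Step 2, which rebuilds a subpiece's structures for every source and so forces the subpieces to be small. We also leave open whether the exponent $2/3$ can be beaten with worst-case update time, with insertions of edges outside the original planar graph, or for maintaining the exact value of the girth.
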